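\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hm}{\mathcal{H}^{m-1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{On the torsion function and the distribution of eigenvalues:\\ an unconditional landscape law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $u$ be the torsion function of the $p$-Laplacian with a potential $V\ge0$ on an arbitrary open set in $\R^m$. We show that the number of eigenvalues below $\mu$ is comparable to $\mu^{m/p}|\{u^{1-p}<\mu\}|$, up to a factor and a dilation of $\mu$ which depend on $m$ and $p$ only. This holds for all $\mu$ with Dirichlet boundary conditions. With Robin conditions of parameter $b$ it holds for $\mu\le b^{p/(p-1)}$, and with explicit corrections for larger $\mu$. For $p=2$ we obtain the two-sided landscape law of David, Filoche and Mayboroda for every non-negative potential, with no doubling hypothesis. At the bottom of the spectrum we obtain a bound for the Robin $p$-torsion function which does not involve the measure of the set, as expected by van den Berg and Bucur. For the Anderson model we find, in every dimension, the exact constant relating the low eigenvalues to the local maxima of $u$.
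\end{abstract}
\begin{center}\textbf{Keywords}: Torsion function, landscape law, Robin boundary conditions, $p$-Laplacian.\end{center}

\section{Introduction}\label{sec1}
Consider a non-empty open set $\Om\subset\R^m$, numbers $1<p<\infty$ and $0<b\le\infty$, and a potential $0\le V\in L^1_{\rm loc}(\Om)$. The torsion function is the smallest non-negative solution of
\[
-\Delta_pu+Vu^{p-1}=1\ \text{ in }\Om,\qquad |\nabla u|^{p-2}\frac{\partial u}{\partial n}+bu^{p-1}=0\ \text{ on }\partial\Om,
\]
where $b=\infty$ stands for the Dirichlet condition. We ask how much of the spectrum can be read off from this one function, if nothing is known about $\Om$ or $V$.

For the bottom $\lb_1$ of the spectrum and $V=0$ much is known. If $p=2$ and $b=\infty$, then $1\le\lb_1\|u\|_\infty\le C_m$ on every open set with $\lb_1>0$ \cite{BC}; see \cite{BaC} for simply connected planar sets and \cite{Vogt} for the size of $C_m$. Van den Berg and Bucur \cite{BB} extended the upper bound to $b=\infty$ and all $p$, and, with a logarithmic factor, to $p=2$ and all $b$. For $p\ne2$ and $b<\infty$ their estimate depends on $|\Om|$, and they left open whether this can be avoided. Recent work on Robin torsion and the first eigenvalue includes \cite{BMS,BCS}.

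For $p=2$ the function $u$ is also known as the localisation landscape \cite{FM}. It was observed numerically in \cite{ADJMF,ADFJM} that the \emph{effective potential}
\[
W=u^{1-p}
\]
predicts far more than $\lb_1$. Weyl's formula, with $W$ in place of $V$, approximates the eigenvalue counting function $N(\mu)$ even at energies where the usual formula fails. To state the rigorous results, let $N_u(\mu)$ be the number of cubes in the grid of mesh $\mu^{-1/p}$ which meet $\{W<\mu\}$ in a set of positive measure. David, Filoche and Mayboroda \cite{DFM} proved, for $p=2$ on a torus and all small $\alpha>0$, that
\begin{equation}\label{dfm}
C_1\alpha^mN_u(C_2\alpha^{m+2}\mu)-C_3N_u(C_2\alpha^{m+4}\mu)\le N(\mu)\le N_u(C_4\mu).
\end{equation}
They removed the negative term when $u^2$ satisfies a doubling condition, with constants depending on that condition, and in expectation for Anderson potentials. Lattice versions are given in \cite{AFMWZ}. Further two-sided bounds in terms of $u$ were obtained in \cite{Poggi,BFS1,BFS2}, under doubling or Kato type conditions on $V$ which again enter the constants. Two-sided bounds expressed through capacities or averages of $V$ on cubes are much older \cite{Roz,Fef}. We shall prove that the landscape law needs no hypothesis on $V\ge0$ or on $\Om$, and that it does not depend on linearity.

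We use Maz'ya's framework for arbitrary open sets \cite{M,Dan,AW}. Let $\nu$ be the sum of the measures $V\,dx$ on $\Om$ and $b\Hm$ on $\partial\Om$, and put
\[
\Q(f,g)=\int_\Om|\nabla f|^{p-2}\nabla f\cdot\nabla g+\int|f|^{p-2}fg\,d\nu,\qquad q(f)=\Q(f,f).
\]
Write $\|\cdot\|$ for the norm of $L^p(\Om)$. Let $X_0$ consist of the $f\in W^{1,p}(\Om)\cap C_c(\overline\Om)$ with $q(f)<\infty$, and let $X$ be the closure of $X_0$ in $W^{1,p}(\Om)\times L^p(\nu)$. If $b=\infty$ we replace $C_c(\overline\Om)$ by $C_c(\Om)$ and omit the boundary part of $\nu$. The eigenvalues and their counting function are
\[
\lb_k=\inf_{K}\max_{f\in K}q(f),\qquad N(\mu)=\#\{k:\lb_k<\mu\}.
\]
Here $K$ runs over the compact symmetric subsets of $\{f\in X:\|f\|=1\}$ of Krasnoselskii genus at least $k$, that is, admitting no odd continuous map into $\R^{k-1}\setminus\{0\}$. For $p=2$, $N(\mu)$ is the dimension of the spectral subspace of $[0,\mu)$.

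For $j\in\mathbb N$ let $u_j\in X$ be the unique solution of
\begin{equation}\label{uj}
\Q(u_j,\varphi)+j^{-1}\int_\Om|u_j|^{p-2}u_j\varphi=\int_{\Om\cap B(0,j)}\varphi,\qquad\varphi\in X.
\end{equation}
The $u_j$ increase with $j$, and $u:\Om\to[0,\infty]$ is defined as their limit. If $|\Om|<\infty$ this is the minimiser of $q(f)-p\int_\Om f$. Outside $\Om$ we put $u=0$ and $W=\infty$. Our main results follow; infinite values are allowed in both.

\begin{theorem}\label{T1}
There is a constant $C$, depending on $m$ and $p$ only, such that for all $\Om$, $V$, $b$ and all $\mu>0$,
\begin{equation}\label{main}
C^{-1}\mu^{m/p}\Big|\Big\{W<\frac{\mu}{C(\log\Lambda)^{p-1}}\Big\}\Big|\le N(\mu)\le C\Lambda^m\mu^{m/p}\,|\{W<2\mu\}|,
\end{equation}
where $\Lambda=2+b^{-1}\mu^{(p-1)/p}$. In the Dirichlet case $\Lambda=2$.
\end{theorem}

\begin{theorem}\label{T2}
There is a constant $C$, depending on $m$ and $p$ only, such that for all $\Om$, $V$, $b$ and all finite $\mu$ with $0<\mu\le b^{p/(p-1)}$,
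\begin{equation}\label{law}
N_u(\mu/C)\le N(\mu)\le N_u(C\mu).
\end{equation}
\end{theorem}

Both theorems also hold on a torus, and for measurable uniformly elliptic coefficients (Remark \ref{R2}). So the negative term in \eqref{dfm} is never needed. The factor $\Lambda^m$ in \eqref{main} is optimal, and so is the logarithm, at least for $p\ge2$ and $m\ge2$ (Remark \ref{R1}).

The $L^\infty$ bounds recalled above correspond to a single value of $\mu$. Since $N(\lb_1)=0$, the set on the left of \eqref{main} is null for $\mu=\lb_1>0$. Together with Lemma \ref{hardy} this shows that $u$ is bounded exactly when $\lb_1>0$, and that then
\begin{equation}\label{sup}
\lb_1^{-1/(p-1)}\le\|u\|_\infty\le C\lb_1^{-1/(p-1)}\log\big(2+b^{-1}\lb_1^{(p-1)/p}\big).
\end{equation}
This settles the case left open in \cite{BB}. For $b=\infty$ we may also integrate \eqref{main} against $\mu^{-s-1}d\mu$. We find that
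\[
\sum_k\lb_k^{-s}\asymp\int_\Om W^{\frac mp-s}\quad(s>m/p),\qquad\text{and in particular}\qquad\int_\Om u\asymp\sum_k\lb_k^{-\frac mp-\frac1{p-1}},
\]
with constants depending on $m,p,s$ only. For $p=2$ the last relation is close to the comparison of heat content and heat trace in \cite{BD}.

The lower bound in \eqref{main} is the main point. We remove the spectrum below a multiple of $\mu$ by raising the potential on a set of measure at most $C\mu^{-m/p}N(\mu)$. The torsion function of the new operator is then bounded. If its source is doubled, an $L^1$ comparison shows that it dominates $u$ outside a set of measure at most $C\mu^{-m/p}N(\mu)$. No regularity of $u$ is used.

Theorem \ref{T1} is proved in Section \ref{sec2} and Theorem \ref{T2} in Section \ref{sec3}. Section \ref{sec4} concerns a second observation of \cite{ADFJM}: for random potentials, the product of $\lb_k$ and the $k$-th highest local maximum of $u$ is close to $1+m/4$. In Theorem \ref{T3} we show that in large boxes this product converges, uniformly over a wide range of $k$, to $\lb_B/(2m)$, where $\lb_B$ is the first Dirichlet eigenvalue of the unit ball. The case $k=1$ on the lattice is a conjecture of S\'anchez-Mendoza \cite{SM}.

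\section{Proof of Theorem \ref{T1}}\label{sec2}
In this section and the next, $C$ and $c$ denote positive constants depending on $m$ and $p$ only, and $p'=p/(p-1)$. In Lebesgue integrals, functions in $X$ are extended by $0$ outside $\Om$. We begin with three elementary facts.

First, $X$ is reflexive and is stable under multiplication by bounded Lipschitz functions on $\R^m$. If $f,g\in X$ and $F$ is Lipschitz with $F(0,0)=0$, then $F(f,g)\in X$. This is clear in $X_0$, and extends to $X$ by weak compactness.

Second, if $\theta$ is Lipschitz and non-decreasing with $\theta(0)=0$, then the monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ gives
\begin{equation}\label{mono}
\Q(f,\theta(f-g))\ge\Q(g,\theta(f-g)).
\end{equation}
Equation \eqref{uj} is solved by minimising a strictly convex, coercive functional. Testing with $(u_j)_-$, $(u_j-u_{j+1})_+$ and $(u_j-j^{1/(p-1)})_+$ shows that $0\le u_j\le u_{j+1}$ and $u_j\le j^{1/(p-1)}$.

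Third, replacing $(\Om,V,b)$ by $(s\Om,s^{-p}V(\cdot/s),s^{1-p}b)$ replaces $\lb_k$ by $s^{-p}\lb_k$ and $u$ by $s^{p'}u(\cdot/s)$. Both theorems are invariant under this scaling, so the value of $\mu$ may be chosen freely.

The next lemma is a form of Maz'ya's inequality \cite{M}. Its use for the Robin problem follows \cite{Dan,BB}.

\begin{lemma}\label{bv}
Let $f\in X$, and let $g=|f|^{p-1}f$ in $\Om$ and $g=0$ elsewhere. Then $g\in BV(\R^m)$ and
\begin{align}
|Dg|(\R^m)&\le C(1+b^{-1})\big(q(f)+\|f\|^p\big),\label{bv1}\\
\|f\|^p&\le C(1+b^{-1})\,|\{g\ne0\}|^{1/m}\big(q(f)+\|f\|^p\big).\label{bv2}
\end{align}
\end{lemma}
\begin{proof}
By lower semicontinuity it suffices to prove \eqref{bv1} for $f\in X_0$. A line $\ell$ parallel to the $i$-th axis meets $\Om$ in open intervals, and each point of $\ell\cap\partial\Om$ is an endpoint of at most two of them. So for almost every $\ell$ the variation of $g$ along $\ell$ is at most $\int_{\ell\cap\Om}|\partial_ig|+2\sum_{\ell\cap\partial\Om}|f|^p$. We integrate over $\ell$. Since orthogonal projection, counted with multiplicity, does not increase $\Hm$,
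\[
|D_ig|(\R^m)\le p\int_\Om|f|^{p-1}|\nabla f|+2\int_{\partial\Om}|f|^p\,d\Hm .
\]
Young's inequality gives \eqref{bv1}. By H\"older's inequality and the Sobolev inequality in $BV$, we have $\int|g|\le C|\{g\neq0\}|^{1/m}|Dg|(\R^m)$. This gives \eqref{bv2}.
\end{proof}

The following Hardy inequality is well known for $b=\infty$; see \cite{BR,DFM}.

\begin{lemma}\label{hardy}
For all $f\in X$ we have $\int_\Om W|f|^p\le q(f)$.
\end{lemma}
\begin{proof}
By Fatou's lemma we may take $f\in X_0$. Let $\varphi=|f|^p(u_j+\eps)^{1-p}$ and $a=|f||\nabla u_j|/(u_j+\eps)$. Then
\[
|\nabla u_j|^{p-2}\nabla u_j\cdot\nabla\varphi\le pa^{p-1}|\nabla f|-(p-1)a^p\le|\nabla f|^p,
\]
and $u_j^{p-1}\varphi\le|f|^p$. Since $u_j\le u$, \eqref{uj} gives $\int_{B(0,j)}|f|^p(u+\eps)^{1-p}\le q(f)+j^{-1}\|f\|^p$. Let $j\to\infty$ and then $\eps\downarrow0$.
\end{proof}

We call $v\in X$ a \emph{subsolution} if $v\ge0$ and $\Q(v,\varphi)\le\int_\Om\varphi$ for all $0\le\varphi\in X$. Each $u_j$ is a subsolution. Let $v$ be a subsolution, $t\ge0$ and $w=(v-t)_+$, and let $\eta\ge0$ be a bounded Lipschitz function in $L^p(\R^m)$. Testing with $\eta^pw$ and using $v^{p-1}w\ge w^p$ gives
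\[
\int_\Om\eta^p|\nabla w|^p+\int\eta^pw^p\,d\nu\le\int_\Om\eta^pw+p\int_\Om(\eta|\nabla w|)^{p-1}|\nabla\eta|\,w .
\]
By Young's inequality we obtain the Caccioppoli inequality
\begin{equation}\label{cacc}
q(\eta w)\le C_0\int_\Om\big(\eta^pw+|\nabla\eta|^pw^p\big),\qquad C_0=C_0(p).
\end{equation}

\begin{lemma}\label{dg}
There is $c>0$ such that the following holds. If $v$ is a subsolution, $t\ge0$, $\rho>0$ and
\[
\int_{B(y,\rho)}(v-t)_+^p\le c\,(1+b^{-1}\rho^{1-p})^{-m}\rho^{m+pp'},
\]
then $v\le t+\rho^{p'}$ a.e.\ in $B(y,\rho/2)$.
\end{lemma}
\begin{proof}
This is De Giorgi's iteration. By scaling let $\rho=1$. Put $B_i=B(y,2^{-1}+2^{-i-1})$, $t_i=t+1-2^{-i}$ and $Y_i=\int_{B_i}(v-t_i)_+^p$. Let $w=(v-t_{i+1})_+$. Let $0\le\eta\le1$ equal $1$ on $B_{i+1}$ and vanish outside $B_i$, with $|\nabla\eta|\le2^{i+2}$. We have $|B_i\cap\{w>0\}|\le2^{p(i+1)}Y_i$ and $w\le1_{\{w>0\}}+w^p$. So \eqref{cacc} gives $q(\eta w)+\|\eta w\|^p\le C2^{pi}Y_i$, and \eqref{bv2} gives
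\[
Y_{i+1}\le C(1+b^{-1})2^{2pi}Y_i^{1+1/m}.
\]
If $C(1+b^{-1})Y_0^{1/m}\le2^{-2pm}$, then by induction $Y_i\le2^{-2pmi}Y_0\to0$.
\end{proof}

We now combine an exponential weight of Agmon type with a differential inequality for truncations, similar to the one in \cite[Section 4.2]{BB}. It is important that the first bound below does not depend on $b$.

\begin{lemma}\label{gap}
Suppose that $q(f)\ge\|f\|^p$ for all $f\in X$. Then every subsolution $v$ satisfies
\[
\sup_{y\in\R^m}\int_{B(y,\sqrt m)}v^p\le C,\qquad\|v\|_{L^\infty(\Om)}\le C\log(2+b^{-1}).
\]
\end{lemma}
\begin{proof}
Fix $y$ and let $\eta(x)=e^{-\delta|x-y|}$, where $C_0\delta^p=1/2$. The measure $d\sigma=\eta^pdx$ on $\Om$ has mass at most $C$. Put $F(t)=\int(v-t)_+d\sigma$. By the hypothesis and \eqref{cacc},
\begin{equation}\label{rev}
\int(v-t)_+^p\,d\sigma\le2C_0F(t).
\end{equation}
H\"older's inequality now gives $F(t)^p\le2C_0F(t)\,\sigma(\{v>t\})^{p-1}$. Hence $F(t)\le C_1\sigma(\{v>t\})$, with $C_1=(2C_0)^{1/(p-1)}$. In particular $F(0)\le C$. Since $F'(t)=-\sigma(\{v>t\})$ a.e., it follows that $F(t)\le Ce^{-t/C_1}$. By \eqref{rev},
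\[
\int_{B(y,\sqrt m)}(v-t)_+^p\le Ce^{-t/C_1},\qquad t\ge0 .
\]
The choice $t=0$ gives the first bound. If $t$ is a large multiple of $\log(2+b^{-1})$, then Lemma \ref{dg} applies with $\rho=1$ at every $y$. This gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We start with the lower bound. For $z\in\Z^m$ let $Q_z=z+(-1,1)^m$. Choose Lipschitz functions $\chi_z\ge0$, supported in $Q_z$, with $\sum_z\chi_z^p=1$ and $|\nabla\chi_z|\le C$. Then
\begin{equation}\label{ims}
\sum_zq(\chi_zf)\le2^{p-1}q(f)+C_2\|f\|^p,\qquad f\in X,
\end{equation}
with $C_2=C_2(m,p)$. By scaling we may assume that $\mu=2^{p-1}+C_2$. We may also assume that $N(\mu)<\infty$.

Let $Z$ be the set of $z$ for which there is $f_z\in X$ with $q(\chi_zf_z)<\mu\|\chi_zf_z\|^p$. Suppose that $k$ points of $Z$ are congruent modulo $2\Z^m$. The corresponding functions $\chi_zf_z$ have disjoint supports, so $q<\mu$ on the unit sphere of their span. This sphere has genus $k$ by the Borsuk--Ulam theorem, so $k\le N(\mu)$. Therefore
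\begin{equation}\label{Z}
\#Z\le2^mN(\mu).
\end{equation}
Let $E=\bigcup_{z\in Z}Q_z$. By \eqref{ims}, for every $f\in X$,
\[
\mu\int_{\Om\setminus E}|f|^p\le\mu\sum_{z\notin Z}\|\chi_zf\|^p\le2^{p-1}q(f)+C_2\|f\|^p .
\]
By the choice of $\mu$ this implies that
\begin{equation}\label{filled}
q(f)+\mu\int_E|f|^p\ge\|f\|^p .
\end{equation}

Let $0\le v_j\in X$ solve \eqref{uj} with the potential $V+\mu1_E$ and twice the source:
\begin{equation}\label{vj}
\Q(v_j,\varphi)+j^{-1}\int_\Om v_j^{p-1}\varphi+\mu\int_Ev_j^{p-1}\varphi=2\int_{B(0,j)}\varphi,\qquad\varphi\in X .
\end{equation}
Then $2^{-1/(p-1)}v_j$ is a subsolution for the potential $V+\mu1_E$. This potential has the same space $X$, and by \eqref{filled} Lemma \ref{gap} applies to it. Using also H\"older's inequality on each $Q_z$ and \eqref{Z}, we get
\begin{equation}\label{vb}
v_j\le T:=C\log\Lambda,\qquad\int_Ev_j^{p-1}\le CN(\mu).
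\end{equation}
Now take $\varphi=\min\{\eps^{-1}(u_j-v_j)_+,1\}$ in \eqref{uj} and \eqref{vj}, and subtract. By \eqref{mono},
\[
0\le\Q(u_j,\varphi)-\Q(v_j,\varphi)+j^{-1}\int_\Om(u_j^{p-1}-v_j^{p-1})\varphi=\mu\int_Ev_j^{p-1}\varphi-\int_{B(0,j)}\varphi .
\]
Letting $\eps\downarrow0$ and using \eqref{vb}, we obtain
\[
|B(0,j)\cap\{u_j>T\}|\le|B(0,j)\cap\{u_j>v_j\}|\le CN(\mu).
\]
The sets on the left increase to $\{u>T\}=\{W<T^{1-p}\}$. This proves the lower bound.

For the upper bound we scale so that $\mu=1$. We may assume that $D=\{W<2\}$ has finite measure. Consider a grid of cubes $Q$ of mesh $\ell$, and let $\mathcal F$ be the family of those with $|Q\cap D|\ge|Q|/4$. Then $\#\mathcal F\le4\ell^{-m}|D|$. For $f\in X$ let $g$ be as in Lemma \ref{bv}, and let $g_Q$ be its mean on $Q$. The map $\Phi(f)=(g_Q)_{Q\in\mathcal F}$ is odd and continuous.

Suppose that $\|f\|=1$, $q(f)<1$ and $\Phi(f)=0$. Lemma \ref{hardy} gives $\int_{\Om\setminus D}|g|<1/2$. By the Poincar\'e inequality in $BV$ on each cube and \eqref{bv1},
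\[
\frac12<\int_D|g|\le\sum_Q\int_Q|g-g_Q|+\sum_{Q\notin\mathcal F}|Q\cap D|\,|g_Q|\le C_3\ell\Lambda+\frac14 ,
\]
with $C_3=C_3(m,p)$. This is impossible for $\ell=(4C_3\Lambda)^{-1}$. For this $\ell$, every compact symmetric set on which $\|f\|=1$ and $q<1$ therefore has genus at most $\#\mathcal F$. Hence $N(1)\le\#\mathcal F\le C\Lambda^m|D|$.
\end{proof}

\begin{remark}\label{R1}
Both Robin corrections in \eqref{main} are needed. Let $\Om$ be a ball of radius $r$, with $V=0$, $b=1$ and $\mu=2m/r$. The constant test function shows that $N(\mu)\ge1$. As $r\downarrow0$ we have $\Lambda\to\infty$, while $\Lambda^m\mu^{m/p}|\Om|$ stays bounded. So the order $\Lambda^m$ is optimal.

Next let $m\ge2$, $p\ge2$, $\ell\ge2$, and
\[
\Om=\{(t,y)\in(0,\ell)\times\R^{m-1}:|y|<e^{-t}\},\qquad V=1_{\{t<1\}},\qquad b=(2\ell e^{\ell})^{1-p}.
\]
The constant test function gives $\lb_1\le C$. Integration by parts gives
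\[
\int_0^\ell|F|^pe^{-(m-1)t}dt\le C\int_0^\ell|F'|^pe^{-(m-1)t}dt+C\int_0^1|F|^pdt .
\]
Applying this along the curves $t\mapsto(t,e^{-t}y)$, $|y|<1$, shows that $\lb_1\ge c$. The function $w=\pi^{-1}\ell\sin(\pi t/\ell)-|y|^2$ satisfies $-\Delta_pw+V|w|^{p-2}w\le C$. On $\partial\Om$ we have $\partial w/\partial n\le-e^{-\ell}/2$ and $|w|\le\ell$, so that $|\nabla w|^{p-2}\partial w/\partial n+b|w|^{p-2}w\le0$. By comparison $u\ge cw$, and so $\|u\|_\infty\ge c\ell$. Thus the logarithm in \eqref{sup}, and hence in \eqref{main}, has the right order.
\end{remark}

\section{The landscape law}\label{sec3}
To pass from Theorem \ref{T1} to Theorem \ref{T2} we must count cubes which meet $\{W<\mu\}$ only in a thin set. We do not estimate such cubes one at a time. We show instead that each lies in a ball, possibly much larger, of which a fixed proportion belongs to $\{W<2^{p-1}\mu\}$.

\begin{lemma}\label{cubes}
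If $\mu\le b^{p'}$, then $N_u(\mu)\le C\mu^{m/p}|\{W<2^{p-1}\mu\}|$.
\end{lemma}
\begin{proof}
By scaling let $\mu=1$, so that $b\ge1$. Put $D=\{u>1/2\}=\{W<2^{p-1}\}$. Suppose that
\begin{equation}\label{sparse}
|D\cap B(x,r)|\le\eps r^m\quad\text{for all }r>0,
\end{equation}
where $\eps=\eps(m,p)$ will be chosen below. Let $\rho_i=2^{i-1}$ and $r_i=2^i\sqrt m$. We claim that for all $j\ge1$ and $i\ge0$,
\begin{equation}\label{ind}
u_j\le\tfrac12+\rho_i^{p'}\quad\text{a.e.\ in }B(x,r_i).
\end{equation}
For fixed $j$ this holds for large $i$, because $u_j$ is bounded. Assume that it holds for $i+1$. If $y\in B(x,r_i)$, then $B(y,\rho_i)\subset B(x,r_{i+1})$, and so
\[
\int_{B(y,\rho_i)}(u_j-\tfrac12)_+^p\le\rho_{i+1}^{pp'}\,\eps\,r_{i+1}^m=C\eps\rho_i^{m+pp'}.
\]
Moreover $b^{-1}\rho_i^{1-p}\le2^{p-1}$. If $\eps$ is small, Lemma \ref{dg} gives \eqref{ind} for $i$. The claim follows by downward induction.

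Taking $i=0$ and $j\to\infty$, we find that $u\le1$ a.e.\ in $B(x,\sqrt m)$. So no cube counted by $N_u(1)$ contains a point satisfying \eqref{sparse}. On all these cubes the Hardy--Littlewood maximal function of $1_D$ therefore exceeds $c\eps$. By the weak $(1,1)$ inequality their total volume $N_u(1)$ is at most $C|D|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Here $2\le\Lambda\le3$. Let $K=K(m,p)$ be large. By Lemma \ref{cubes} and the lower bound in \eqref{main},
\[
N_u(\mu/K)\le CK^{-m/p}\mu^{m/p}|\{W<2^{p-1}\mu/K\}|\le N(\mu).
\]
By the upper bound in \eqref{main},
\[
N(\mu)\le(K\mu)^{m/p}|\{W<K\mu\}|\le N_u(K\mu),
\]
since the cubes counted by $N_u(K\mu)$ cover $\{W<K\mu\}$ up to a null set.
\end{proof}

\begin{remark}\label{R2}
The proofs are unchanged if $|\nabla f|^p$ is replaced by $(A\nabla f\cdot\nabla f)^{p/2}$, with $A(x)$ symmetric, measurable, bounded and uniformly elliptic. The constants then depend also on the ellipticity bounds.

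For $b=\infty$ and $\mu\ge CR^{-p}$ the proofs also apply to open subsets of the torus $\R^m/R\Z^m$. This includes the whole torus, which is the setting of \cite{DFM}. One adjusts each mesh by a factor of at most $2$, so that the grid fits the torus with an even number of cubes on each side. In Lemma \ref{gap} one uses the distance on the torus. Lemma \ref{dg}, whose proof is local, and the induction \eqref{ind} are applied to periodic extensions.
\end{remark}

\section{Torsion function and eigenvalues for the Anderson model}\label{sec4}
In this section $p=2$ and $b=\infty$, and $\omega_m$ is the volume of the unit ball. Let $\xi_z\ge0$, $z\in\Z^m$, be independent and identically distributed, and not almost surely $0$. Put $h(t)=-\log\Pa(\xi_0\le t)$. We assume that $h(t)<\infty$ for $t>0$, and that
\begin{equation}\label{slow}
\lim_{t\downarrow0}h(at)/h(t)=1\quad\text{for all }a>0 .
\end{equation}
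This holds if $0<\Pa(\xi_0=0)<1$, and also if $\Pa(\xi_0\le t)\sim ct^\alpha$ as $t\downarrow0$ for some $c,\alpha>0$. In particular it covers the Bernoulli and uniform distributions.

Let $V=\xi_z$ on the \emph{cell} $z+[0,1)^m$. Let $\lb_k$ and $u$ be the eigenvalues and the torsion function of $H=-\Delta+V$ on $\Om_n=(-n,n)^m$. For each cell in $\Om_n$ which contains points of local maximum of $u$, record the supremum of $u$ over these points. Denote the resulting numbers by $M_1\ge M_2\ge\cdots$.

\begin{theorem}\label{T3}
For every $m\ge1$ and $0\le\gamma<m$, almost surely,
\[
\lim_{n\to\infty}\ \max_{1\le k\le n^\gamma}\Big|\lb_kM_k-\frac{\lb_B}{2m}\Big|=0 .
\]
The same holds for the lattice operator $-\Delta+\xi$ on $\{-n,\dots,n\}^m$ with zero boundary values.
\end{theorem}

For $m=1,2,3$ the limit is $1.233\ldots$, $1.445\ldots$ and $1.644\ldots$, while the empirical values in \cite{ADFJM} are $1+m/4$. The case $m=k=1$ was treated in \cite{CWZ,SM}. In \cite{SM} the lattice statement for $k=1$ was conjectured in all dimensions, for the two classes of distributions mentioned above, and the lower bound was proved. Our coarse graining is of the kind used for Lifshitz tails \cite{Sz}. The upper bound for $u$ comes from Talenti's inequality \cite{Tal}.

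\subsection{Exceptional cells}
Let $L\ge4m$ and $r\ge L^2$. Tile $\R^m$ by cubic \emph{blocks} of side $s=\lfloor r/L\rfloor$, each a union of cells. A block is \emph{clear} if $V>L^2r^{-2}$ on at most $s^m/L$ of its cells. The cell with index $z$ is \emph{$r$-exceptional} if the clear blocks meeting $B(z,Lr)$ have total volume greater than $\omega_mr^m$. The first lemma is deterministic.

\begin{lemma}\label{det}
Given $\eps\in(0,1)$ and $K\ge1$, there is $L_0=L_0(\eps,K,m)$ such that the following holds for $L\ge L_0$, $r\ge L^2$ and every $x$ in a cell which is not $r$-exceptional.
\begin{enumerate}
\item[(i)] If $\|u\|_\infty\le Kr^2$, then $u(x)\le(1+\eps)r^2/(2m)$.
\item[(ii)] If $f\in H^1_0(B(x,Kr))$, then $\int(|\nabla f|^2+Vf^2)\ge(1-\eps)\lb_Br^{-2}\int f^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that there are counterexamples with $L\to\infty$. Move $x$ to the origin and divide lengths by $r$. The potential becomes $\tilde V=r^2V(x+r\,\cdot)$, and the blocks have side at most $1/L$. A block $Q$ which is not clear contains a set $S$ with $|S|\ge|Q|/L$ on which $\tilde V>L^2$. By Poincar\'e's inequality, for $w\in H^1(Q)$,
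\[
\int_Qw^2\le CL\Big(L^{-2}\int_Q|\nabla w|^2+\int_Sw^2\Big)\le\frac CL\int_Q(|\nabla w|^2+\tilde Vw^2).
\]
Let $w_L$ be functions for which $\int_{B}(|\nabla w_L|^2+\tilde Vw_L^2+w_L^2)$ is bounded for each ball $B$. A subsequence converges to some $w$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. By the last inequality, the restrictions of $w_L$ to the clear blocks also converge to $w$ in $L^2_{\rm loc}$. Fatou's lemma then gives
\begin{equation}\label{supp}
|\{w\ne0\}|\le\omega_m .
\end{equation}

For (ii), let $w_L$ be the rescaled counterexamples, normalised in $L^2$. Then $\int w^2=1$ and $\int|\nabla w|^2\le(1-\eps)\lb_B$. Together with \eqref{supp} this contradicts the Faber--Krahn inequality.

For (i), let $w_L=r^{-2}u(x+r\,\cdot)$. Then $0\le w_L\le K$ and $-\Delta w_L\le1$ in $\R^m$, and \eqref{cacc} gives the required local bounds. The limit satisfies $0\le w\le K$ and $-\Delta w\le1$. By \eqref{supp} and the Caccioppoli inequality, $w\in H^1(\R^m)$. Let $\sigma(t)=|\{w>t\}|$. Testing with truncations of $w$ gives $-\frac d{dt}\int_{\{w>t\}}|\nabla w|^2\le\sigma(t)$. As in \cite{Tal}, the coarea formula and the isoperimetric inequality then give
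\[
m^2\omega_m^{2/m}\le-\sigma(t)^{\frac2m-1}\sigma'(t)\quad\text{for a.e. }t\in(0,\|w\|_\infty).
\]
Integrating and using \eqref{supp}, we get $\|w\|_\infty\le1/(2m)$. Finally $w_L\le e^{t\Delta}w_L+t$ for all $t>0$, so that
\[
\limsup_Lw_L(0)\le(e^{t\Delta}w)(0)+t\le\frac1{2m}+t .
\]
For small $t$ this contradicts $w_L(0)>(1+\eps)/(2m)$.
\end{proof}

Put $I(r)=\omega_mr^mh(r^{-2})$. This function is non-decreasing, and $I(ar)/I(r)\to a^m$ as $r\to\infty$ by \eqref{slow}. Note that $h$ is bounded below by a positive constant near $0$.

\begin{lemma}\label{prob}
Given $\delta>0$, there is $L_1$ such that for each $L\ge L_1$ and all sufficiently large $r$, a given cell is $r$-exceptional with probability at most $e^{-(1-\delta)I(r)}$.
\end{lemma}
\begin{proof}
There are at most $(eL)^{s^m/L}$ ways to choose $\lfloor s^m/L\rfloor$ cells in a block. So a block is clear with probability at most
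\[
(eL)^{s^m/L}\exp\big(-(1-L^{-1})s^mh(L^2r^{-2})\big)\le\exp\big(-(1-\delta/2)s^mh(r^{-2})\big),
\]
where we first take $L$ large, and then $r$ large using \eqref{slow}. The blocks are independent, and the number of them meeting $B(z,Lr)$ is bounded in terms of $L$ and $m$. We conclude by summing over the families of such blocks with total volume greater than $\omega_mr^m$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
For $2^{i-1}<n\le2^i$ let $\rho=\inf\{r:I(r)\ge i\log2\}$, and for $a>0$ put $r_a=a^{1/m}\rho$. Then $I(r_a)\sim a\log n$ and $r_a=O(\log n)$. We write \emph{eventually} for ``almost surely, for all large $n$''. Fix $a,\eps>0$. By Lemma \ref{prob}, Markov's inequality and the Borel--Cantelli lemma along $n=2^i$, for each sufficiently large $L$ we have eventually
\begin{equation}\label{count}
\#\{r_a\text{-exceptional cells in }\Om_{2n}\}\le n^{m-a+\eps}.
\end{equation}

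We first show that there is a constant $K_0$ such that eventually
\begin{equation}\label{apriori}
\|u\|_\infty\le K_0\rho^2 .
\end{equation}
Use \eqref{count} with $a=m+1$, $\eps=1/2$ and a fixed $L$, and put $r=r_{m+1}$. Eventually no cell in $\Om_{2n}$ is $r$-exceptional. For each $x\in\Om_n$ the set $\{V>r^{-2}\}\cap B(x,2Lr)$ then has volume at least $\omega_mr^m/L$. Let $Y\in[0,1]$ be the proportion of the time interval $[0,r^2]$ which Brownian motion, started at $x$, spends in $\{V>r^{-2}\}$. Then $\E_xY\ge c_0$, where $c_0=c_0(L,m)>0$. By the Feynman--Kac formula,
\[
(e^{-r^2H}1)(x)\le\E_xe^{-Y}\le1-c_0/2 .
\]
Hence $u=\int_0^\infty e^{-tH}1\,dt\le2r^2/c_0$, which proves \eqref{apriori}.

Let $\mathcal M(t)=\#\{k:2mM_k>t\}$. Fix $a>0$ and $\eps\in(0,1/4)$, and put $r=r_a$. We claim that eventually
\begin{equation}\label{up}
\max\big\{N((1-2\eps)\lb_Br^{-2}),\ \mathcal M((1+\eps)r^2)\big\}\le n^{m-a+2\eps},
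\end{equation}
and, if $a<m$,
\begin{equation}\label{low}
\min\big\{N((1+\eps)\lb_Br^{-2}),\ \mathcal M((1-2\eps)r^2)\big\}\ge n^{m-a-\eps}.
\end{equation}
Choose $K\ge4K_0a^{-2/m}$ so large that there is a partition $\sum_i\chi_i^2=1$ with $\sum_i|\nabla\chi_i|^2\le\eps\lb_Br^{-2}$, where $\chi_i$ is supported in $B(x_i,Kr)$ and the $x_i$ lie in distinct cells. Then choose $L$ large enough for Lemma \ref{det}, for Lemma \ref{prob} with $\delta=1/4$, and for \eqref{count}.

The bound for $\mathcal M$ in \eqref{up} follows from Lemma \ref{det}(i), \eqref{count} and \eqref{apriori}. For the bound on $N$, let $f\in H^1_0(\Om_n)$. Whenever $x_i$ lies in an $r$-exceptional cell of $\Om_{2n}$, we require $\chi_if$ to be orthogonal to the Dirichlet eigenfunctions of $-\Delta$ on $B(x_i,Kr)$ with eigenvalues below $\lb_Br^{-2}$. The number of these eigenfunctions depends on $K$ and $m$ only. For the other $i$, either $\chi_if=0$ or Lemma \ref{det}(ii) applies. Therefore
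\[
q(f)=\sum_iq(\chi_if)-\int f^2\sum_i|\nabla\chi_i|^2\ge(1-2\eps)\lb_Br^{-2}\|f\|^2
\]
on a subspace whose codimension is at most a constant times $n^{m-a+\eps}$. This proves \eqref{up}.

To prove \eqref{low}, consider the balls $B(y,r)\subset\Om_n$ with $y\in\lceil(\log n)^2\rceil\Z^m$. There are $n^{m-o(1)}$ of them. Call such a ball \emph{good} if $V\le\eps r^{-2}$ on it. These events are independent, and by \eqref{slow} each has probability $n^{-a+o(1)}$. By Chernoff's bound, eventually there are at least $n^{m-a-\eps}$ good balls. Their first Dirichlet eigenfunctions give the bound for $N$ in \eqref{low}, since $\lb_B>1$.

In a good ball, comparison with $(1-\eps)(r^2-|x-y|^2)/(2m)$ gives $2mu(y)\ge(1-\eps)r^2$. So the component $U_y$ of $\{2mu>(1-2\eps)r^2\}$ containing $y$ contains a local maximum of $u$. It remains to show that these maxima lie in distinct cells.

By Lemma \ref{det}(i) and \eqref{apriori}, every cell meeting $U_y$ is $(r/2)$-exceptional. By Lemma \ref{prob}, a given cell has this property with probability at most $n^{-\beta}$, where $\beta=2^{-m-1}a$. Fix an integer $J>(m+2)/\beta$. If $U_y\not\subset B(y,3JLr)$, then $U_y$ contains points at distances $3Lr,6Lr,\dots,3JLr$ from $y$. For any $J$ cells containing such points, the events of being $(r/2)$-exceptional are independent. So the probability that, for some $y$, there are $J$ exceptional cells in such a position is
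\[
O\big(n^m(\log n)^{mJ}n^{-\beta J}\big),
\]
which is summable in $n$. Thus eventually all the sets $U_y$ have diameter $O(\log n)$, and no two of them meet the same cell. This proves \eqref{low}.

Now let $\eps<\min\{1,m-\gamma\}/4$, and apply \eqref{up} and \eqref{low} to the finitely many $a\in\eps\mathbb N$ with $a\le m+1$. Write $k\le n^\gamma$ as $k=n^{m-\alpha}$, with $\alpha\in[m-\gamma,m]$. Among these values of $a$ choose $a_-\in[\alpha-2\eps,\alpha-\eps]$ and $a_+\in[\alpha+3\eps,\alpha+4\eps]$. Then $n^{m-a_++2\eps}<k\le n^{m-a_--\eps}$. So eventually, for all such $k$,
\[
(1-2\eps)r_{a_+}^{-2}\le\lb_k/\lb_B\le(1+\eps)r_{a_-}^{-2},\qquad(1-2\eps)r_{a_-}^2\le2mM_k\le(1+\eps)r_{a_+}^2 .
\]
Since $r_{a_+}/r_{a_-}=(a_+/a_-)^{1/m}=1+O(\eps)$, the first assertion of the theorem follows.

On the lattice we identify functions with their piecewise constant extensions, replace gradients by differences, and use nearest-neighbour connectedness. The Caccioppoli inequality and the localisation formula, with an error $O((Kr)^{-2})\|f\|^2$, follow from
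\[
q(\eta f)=\langle Hf,\eta^2f\rangle+\sum_{\text{edges }xy}f(x)f(y)(\eta(x)-\eta(y))^2 .
\]
In Lemma \ref{det} the discrete Poincar\'e inequality applies on each block. As the mesh $1/r$ tends to $0$, bounded discrete energy gives compactness in $L^2_{\rm loc}$, a limit in $H^1_{\rm loc}$ and lower semicontinuity of the energy. The inequality $-\Delta w_L\le1$ passes to the limit in distributions. By the local central limit theorem the rescaled lattice heat kernel converges in $L^1$ to the Gaussian one, which is what the last step of Lemma \ref{det} and the proof of \eqref{apriori} require. Finally, $(r^2-|x-y|^2)/(2m)$ has lattice Laplacian $-1$, and the first eigenvalue of a lattice ball of radius $r$ is $(\lb_B+o(1))r^{-2}$. The rest of the proof is the same. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{AW} W. Arendt, M. Warma, The Laplacian with Robin boundary conditions on arbitrary domains, Potential Anal. 19 (2003).
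\bibitem{ADFJM} D. N. Arnold, G. David, M. Filoche, D. Jerison, S. Mayboroda, Computing spectra without solving eigenvalue problems, SIAM J. Sci. Comput. 41 (2019).
\bibitem{ADJMF} D. N. Arnold, G. David, D. Jerison, S. Mayboroda, M. Filoche, Effective confining potential of quantum states in disordered media, Phys. Rev. Lett. 116 (2016).
\bibitem{AFMWZ} D. N. Arnold, M. Filoche, S. Mayboroda, W. Wang, S. Zhang, The landscape law for tight binding Hamiltonians, Comm. Math. Phys. 396 (2022).
\bibitem{BFS1} S. Bachmann, R. Froese, S. Schraven, Counting eigenvalues of Schr\"odinger operators using the landscape function, J. Spectr. Theory 13 (2023).
\bibitem{BFS2} S. Bachmann, R. Froese, S. Schraven, Two-sided Lieb--Thirring bounds, preprint (2024).
\bibitem{BaC} R. Ba\~nuelos, T. Carroll, Brownian motion and the fundamental frequency of a drum, Duke Math. J. 75 (1994).
\bibitem{BMS} R. Barbato, A. L. Masiello, R. Sannipoli, Geometrical bounds for the torsion and the first eigenvalue of the Laplacian with Robin boundary condition, arXiv:2603.26582.
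\bibitem{BB} M. van den Berg, D. Bucur, On the torsion function with Robin or Dirichlet boundary conditions, J. Funct. Anal. 266 (2014).
\bibitem{BC} M. van den Berg, T. Carroll, Hardy inequality and $L^p$ estimates for the torsion function, Bull. Lond. Math. Soc. 41 (2009).
\bibitem{BD} M. van den Berg, E. B. Davies, Heat flow out of regions in $\R^m$, Math. Z. 202 (1989).
\bibitem{BR} L. Brasco, B. Ruffini, Compact Sobolev embeddings and torsion functions, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).
\bibitem{BCS} G. Buttazzo, S. Cito, F. Solombrino, Relations between principal eigenvalue and torsional rigidity with Robin boundary conditions, arXiv:2512.14927.
\bibitem{CWZ} I. Chenn, W. Wang, S. Zhang, Approximating the ground state eigenvalue via the effective potential, Nonlinearity 35 (2022).
\bibitem{Dan} D. Daners, Robin boundary value problems on arbitrary domains, Trans. Amer. Math. Soc. 352 (2000).
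\bibitem{DFM} G. David, M. Filoche, S. Mayboroda, The landscape law for the integrated density of states, Adv. Math. 390 (2021).
\bibitem{Fef} C. Fefferman, The uncertainty principle, Bull. Amer. Math. Soc. 9 (1983).
\bibitem{FM} M. Filoche, S. Mayboroda, Universal mechanism for Anderson and weak localization, Proc. Natl. Acad. Sci. USA 109 (2012).
\bibitem{M} V. Maz'ya, Sobolev Spaces with Applications to Elliptic Partial Differential Equations, Springer, 2011.
\bibitem{Poggi} B. Poggi, Applications of the landscape function for Schr\"odinger operators with singular potentials and irregular magnetic fields, Adv. Math. 445 (2024).
\bibitem{Roz} G. V. Rozenblum, On the eigenvalues of the first boundary value problem in unbounded domains, Math. USSR-Sb. 18 (1972).
\bibitem{SM} D. S\'anchez-Mendoza, Principal eigenvalue and landscape function of the Anderson model on a large box, J. Stat. Phys. 190 (2023).
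\bibitem{Sz} A.-S. Sznitman, Brownian Motion, Obstacles and Random Media, Springer, 1998.
\bibitem{Tal} G. Talenti, Elliptic equations and rearrangements, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976).
\bibitem{Vogt} H. Vogt, $L_\infty$-estimates for the torsion function and $L_\infty$-growth of semigroups satisfying Gaussian bounds, Potential Anal. 51 (2019).
\end{thebibliography}
\end{document}
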